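\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\T}{\otimes}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bW}{\mathbb W}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
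\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Peter-Weyl theorems for parahoric and Kac-Moody parabolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Peter-Weyl theorem for every parabolic subgroup of finite type in a symmetrizable Kac-Moody group, over an arbitrary commutative ring. The space of functions is filtered by the distance from a point of the real weight space, and this point is allowed to vary. In affine type the theorem covers all parahoric groups, twisted or not, at all levels. At level zero the graded pieces are dual to tensor products of global Weyl modules over polynomial highest weight algebras. As applications we obtain the orthogonality of thin and thick Demazure modules and the existence of Joseph's Demazure flags, in all symmetrizable types and all characteristics.
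\end{abstract}

\maketitle

\section*{Introduction}

The goal of this paper is to extend the Peter-Weyl theorem for current groups to all parahoric groups, to Kac-Moody groups and to arbitrary coefficients. We start with what is known.

Let $G$ be a simple simply connected group. Over $\bC$ the algebra of functions on $G$ is the direct sum of the bimodules $V_\la\T V_\la^*$. In positive characteristic the sum has to be replaced by a filtration \cite{Kop}, and van der Kallen \cite{vdK} found such a filtration for the Borel subgroup. Feigin, Khoroshkin and Makedonskyi \cite{FKhM1} proved that the dual space of functions on $G(\bC[[t]])$ has a filtration with subquotients
\[
\bW_\la\T_{\A_\la}\bW_\la^o,
\]
where $\bW_\la$, $\bW_\la^o$ are the left and right global Weyl modules and $\A_\la$ is the highest weight algebra. A counterpart for quantum loop algebras is due to Beck and Nakajima \cite{BN}. The theorem of \cite{FKhM1} was extended to the Iwahori group in \cite{FKhMO} and to the parahoric subgroups of $G[[t]]$ in \cite{FKhM2}. These three papers treat untwisted types in characteristic zero, and they rely on Macdonald polynomials, directly or through BGG reciprocity \cite{CI}.

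Let $\fg$ be a symmetrizable Kac-Moody algebra with set of vertices $I$ and weight lattice $X$. A subset $J\subset I$ of finite type defines a parabolic group scheme $P_J$ over $\bZ$. If $\fg$ is affine, any $J\ne I$ is allowed, and removing the center and the loop rotation from $P_J$ gives a parahoric group $\cP_J$. The current group is one example. Most maximal parahoric groups are not contained in a current group. We write $\vee$ for the restricted dual.

\begin{thma}{\rm (Theorem \ref{thmA} below)}
Let $\fg$ be of any affine type, let $J\subsetneq I$ and let $k$ be a commutative ring. The bimodule $k[\cP_J]$ has an increasing exhaustive filtration with
\[
\gr k[\cP_J]\simeq\bigoplus_\la\big(\bW_\la\T_{\A_\la}\bW_\la^o\big)^\vee,
\]
where $\la$ runs over the $J$-antidominant classical weights. Each $\A_\la$ is a polynomial ring over $k$ with generators of explicit degrees, and $\bW_\la$, $\bW_\la^o$ are free $\A_\la$-modules of finite rank.
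\end{thma}

For $\cP_J=G[[t]]$ these are the usual global Weyl modules, so the case $k=\bC$ recovers Theorem A of \cite{FKhM1}. Their freeness was known in characteristic zero \cite{FL,Nao}, and the independence of local Weyl modules of the characteristic was proved in \cite{BMM}, with a restriction in type $G_2$. We use none of these results.

Theorem A is the level zero case of a statement about arbitrary $\fg$. Let $R$ be the modified hyperalgebra of $P_J$, with weight idempotents $1_\mu$. Fix $c\in X\T\bR$ and put $\phi(\mu)=(\mu-c,\mu-c)$. Let $R_{\le r}$ be the quotient of $R$ by the idempotents with $\phi(\mu)>r$. Let $1_{[r]}$ be the sum of the $1_\xi$ over $J$-antidominant $\xi$ with $\phi(\xi)=r$, and set
\[
\bW_r=R_{\le r}1_{[r]},\qquad \bW_r^o=1_{[r]}R_{\le r},\qquad \A_r=1_{[r]}R_{\le r}1_{[r]}.
\]

\begin{thmb}{\rm (Theorem \ref{thmB} below)}
Let $\fg$ be symmetrizable, $J$ of finite type and $k$ a commutative ring. For every $c$ with $0\le\langle h_j,c\rangle\le1$ for $j\in J$, the spaces $R_{\le r}^\vee$ form an exhaustive filtration of $k[P_J]$, and
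\[
\gr k[P_J]\simeq\bigoplus_r\big(\bW_r\T_{\A_r}\bW_r^o\big)^\vee .
\]
\end{thmb}

For the Borel subgroup there is no condition on $c$. In general the bound $\langle h_j,c\rangle\le 1$ cannot be relaxed (Remark \ref{sharp}). We do not treat non-symmetrizable $\fg$, where $\phi$ is undefined, or $J$ of infinite type, where $P_J$ is not an affine group scheme.

Near $c=0$ the graded pieces are built from Demazure modules. The thin Demazure module $D_\xi$ is generated by an extremal vector of an integrable highest weight module. We denote by $K^\xi$ the quotient of the thick Demazure module by all smaller ones.

\begin{thmc}{\rm (Corollary \ref{BGG}, Proposition \ref{dem} and Theorem \ref{flags} below)}
Let $\fg$ be symmetrizable and let $k$ be a field.
\begin{enumerate}
\item For generic infinitesimal dominant $c$, the graded piece of $k[P_J]$ attached to a $J$-antidominant weight $\xi$ in the Tits cone is $(D_\xi\T K^\xi)^\vee$. For the Borel subgroup, $\Ext^n(D_\xi,(K^\eta)^\vee)$ is $k$ if $n=0$, $\xi=\eta$, and is zero otherwise.
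\item The tensor product of a Demazure module with a dominant character has a filtration by Demazure modules.
\end{enumerate}
\end{thmc}

The orthogonality in (1) was proved over $\bC$ by Cherednik and Kato \cite{ChK} at level one and by Kato \cite{Kat} at all positive levels, for the simply laced untwisted types and the twisted types other than $A_{2l}^{(2)}$. The problem for the other affine and Kac-Moody types is raised in \cite{Kat}. Part (2) answers a question of Joseph \cite{Jos1}. It was known in finite type \cite{Pol,Mat2} and in simply laced type \cite{Jos2}, and \cite{Kat} gives the filtrations between adjacent levels in the types just listed.

Ordering weights by length goes back to \cite{vdK}, and comparing a surjection with a character identity is the method of \cite{FKhM1}. Our main new tool is the motion of the center $c$. It lets us remove weights from a ball one at a time, until a simple reflection or the denominator identity applies. The procedure is close in spirit to Littelmann's paths \cite{Lit} and to the decomposition procedure of \cite{FM}.

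Section \ref{s1} fixes the notation. Section \ref{s2} computes the truncations of the Borel hyperalgebra to balls. Theorems B, A and C are proved in Sections \ref{s3}, \ref{s4} and \ref{s5} respectively.

\section{Notation and background}\label{s1}

\subsection{Notation}
We follow \cite{Kac1}. Let $\fg$ be a symmetrizable Kac-Moody algebra over $\bQ$ with Chevalley generators $e_i,f_i$ and Weyl group $W$. The simple roots $\al_i\in X$ are linearly independent, and the coroots $h_i$ are part of a basis of the dual lattice. The space $E=X\T\bR$ carries a nondegenerate invariant form with $(\al_i,\al_i)>0$. We write $|\mu|^2=(\mu,\mu)$ and $\mu_i=\langle h_i,\mu\rangle$, and fix $\rho\in X$ with all $\rho_i=1$. Let $Q$ be the root lattice. We write $\mu\le\nu$ if $\nu-\mu\in Q_+$, and $[\mu,\nu]$ is the corresponding finite interval. For $J\subset I$ let $X_J^-=\{\mu\in X:\mu_j\le0,\ j\in J\}$. If $J$ is of finite type, $w_J$ is the longest element of $W_J$.

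We order the polynomial ring $\bR[\ep]$ so that $\ep$ is a positive infinitesimal. For $c\in E\T\bR[\ep]$ put $\phi(\mu)=|\mu-c|^2$. A \emph{ball} with center $c$ is a set $\{\mu\in E:\phi(\mu)\le r\}$, where $r\in\bR[\ep]$. The form may be indefinite, so $r$ may be negative and a ball need not be convex. On a finite set any ball agrees with one having real $c$ and $r$. We often use the formula
\begin{equation}\label{string}
\phi(\mu+m\al_i)-\phi(\mu)=|\al_i|^2\,m\,(m+\mu_i-c_i).
\end{equation}

\subsection{Integral forms}
Let $U_\bZ\subset\mathrm U(\fn_+)$ be generated by the divided powers $e_i^{(m)}$, and let $U=k\T U_\bZ$. Its weight spaces $U_\be$ are free of finite rank. The denominator identity says that
\begin{equation}\label{den}
\Big(\sum_\be\operatorname{rk}U_\be\,e^\be\Big)^{-1}=\sum_{w\in W}\sgn(w)e^{\rho-w\rho}=:\sum_\be d(\be)e^\be .
\end{equation}
Hence $d(s_i\be+\al_i)=-d(\be)$. If $\be\ne0$ and $d(\be)\ne0$, then $|\be|^2=2(\rho,\be)>0$. For functions on $X$ we put
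\[
\langle g',g\rangle=\sum_{\ga',\ga}g'(\ga')\,d(\ga'-\ga)\,g(\ga).
\]
The sum is finite if the support of $g'$ is bounded above and that of $g$ is bounded below.

Let $R=R^J$ be the subalgebra of Lusztig's modified enveloping algebra over $k$ \cite{Lus1} generated by the $e_i^{(m)}1_\mu$ and $f_j^{(m)}1_\mu$, where $i\in I$, $j\in J$, $\mu\in X$. It has a triangular decomposition $R=\bigoplus_\mu U\T U_J^-1_\mu$. We write $S=R^\emptyset=\bigoplus_\mu U1_\mu$. The anti-automorphism $\sigma$ fixes the divided powers and sends $1_\mu$ to $1_{-\mu}$. A module is \emph{integrable} if each vector is killed by $e_j^{(m)}$ and $f_j^{(m)}$ for $j\in J$ and large $m$. The operators $\exp(e_j)\exp(-f_j)\exp(e_j)$ then permute the weight spaces according to $W_J$.

\subsection{Truncations}
For $\Si\subset E$ let $R_\Si$ be the quotient of $R$ by the ideal generated by the $1_\ga$ with $\ga\notin\Si$. This commutes with base change. If $\Si$ lies in a ball, then $R_\Si$ is integrable by \eqref{string}. In this case $1_\mu$ and $1_{w\mu}$ are equivalent idempotents of $R_\Si$, and $R_\Si=R_{w\Si}$, for all $w\in W_J$.

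The next lemma is a version of a familiar property of Demazure modules, cf. \cite{Jos1}.

\begin{lem}\label{ext}
Let $0\le c_j<1$ for $j\in J$, let $\mu\in X_J^-$ and $\Si=\{\phi\le\phi(\mu)\}$. Then the map $S_\Si1_\mu\to R_\Si1_\mu$ is bijective.
\end{lem}

\begin{proof}
Let $j\in J$. By \eqref{string}, $\mu+m\al_j\notin\Si$ if $m<0$ or $m>-\mu_j$, and
\begin{equation}\label{closed}
\ga\in\Si,\ \ 0\le m\le-\ga_j\quad\Longrightarrow\quad\ga+m\al_j\in\Si .
\end{equation}
The quotient of $R1_\mu$ by the relations $f_j^{(m)}v=0$ ($j\in J$, $m>0$) is a free $U$-module with generator $v$. In it $f_j^{(p)}e_j^{(m)}v=\binom{p-m-\mu_j}{p}e_j^{(m-p)}v$, which vanishes if $m>-\mu_j\ge m-p$. Therefore the vectors $e_j^{(m)}v$ with $j\in J$, $m>-\mu_j$ generate over $U$ an $R$-submodule. The quotient $N$ is integrable, since $\operatorname{ad}e_j$ is locally nilpotent.

Let $K\subset N$ be the $U$-submodule generated by the $N_\ga$ with $\ga\notin\Si$, so that $N/K=S_\Si1_\mu$. Fix $j$, and let $K_j\subset K$ be generated over $U$ by the $N_\ga$ with $\ga\notin\Si$ and $\ga_j\le0$. By \eqref{closed} this set of weights is stable under subtracting $\al_j$. Hence $K_j$ is an $R^{\{j\}}$-submodule, and the set of weights of $N/K_j$ is $s_j$-invariant. Those with $\ga_j\le0$ lie in $\Si$, so by \eqref{closed} all of them do. Thus $K=K_j$ for every $j$, and $K$ is an $R$-submodule.

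We have obtained $N/K$ from $R1_\mu$ by killing vectors of weights outside $\Si$, and its weights lie in $\Si$. So $N/K=R_\Si1_\mu$.
\end{proof}

Applying $\sigma$ we get the \emph{right version}: $1_\nu S_\Si=1_\nu R_\Si$ if $-1<c_j\le0\le\nu_j$ for $j\in J$ and $\Si=\{\phi\le\phi(\nu)\}$.

\subsection{Parabolic groups}
Let $J$ be of finite type, and let $\mathfrak l$ and $\mathfrak u$ be the Levi factor and the nilradical of the parabolic subalgebra. The group scheme $P_J$ is the semidirect product of the split reductive group $L_J$ and the pro-unipotent group whose coordinate ring is the graded dual of $U_\bZ\cap\mathrm U(\mathfrak u)$, see \cite{Mat3} and \cite[\S\S2--3]{Rou}. The integral PBW theorem and the description of $\bZ[L_J]$ by matrix coefficients \cite{Lus2} give, for $k=\bZ$,
\begin{equation}\label{fun}
\bZ[P_J]=\bigcup_{\Omega\subset X\text{ finite}}\Hom(R_\Omega,\bZ).
\end{equation}
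We need nothing else about $P_J$. For a bimodule $M$ we set $M^\vee=\bigoplus_{\nu,\mu}\Hom_k(1_\nu M1_\mu,k)$, and similarly for one-sided modules.

The form is positive definite on the lattice $Q_J$ spanned by the $\al_j$, $j\in J$. So a ball meets every coset of $Q_J$ in a finite set, and we obtain:
\begin{itemize}
\item[(F)] for fixed $\mu,\nu$, a ball contains only finitely many $\ga$ with $1_\nu R1_\ga\ne0\ne1_\ga R1_\mu$.
\end{itemize}

\section{Truncations to balls}\label{s2}

For $\Si\subset E$ and $\mu,\nu\in\Si$ put
\[
A_\Si(\nu,\mu)=U_{\nu-\mu}\Big/\sum_{\ga\notin\Si}U_{\nu-\ga}U_{\ga-\mu},\qquad
\chi_\Si(\nu,\mu)=\sum_{\substack{\mu=\ga_0<\dots<\ga_n=\nu\\ \ga_p\in\Si}}\ \prod_{p=1}^n\big(-d(\ga_p-\ga_{p-1})\big).
\]
Both are set to zero if $\mu$ or $\nu$ is not in $\Si$. For $\mu,\nu\in X$ we have $A_\Si(\nu,\mu)=1_\nu S_\Si1_\mu$. The matrix $\chi_\Si$ is inverse to $(d(\nu-\mu))_{\nu,\mu\in\Si}$.

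Until Theorem \ref{ball} the ring $k$ is a field, and $a_\Si=\dim A_\Si$. The numbers $a_\Si(\nu,\mu)$ and $\chi_\Si(\nu,\mu)$ depend only on $\Si\cap[\mu,\nu]$. They are invariant under translations and under $(\Si,\nu,\mu)\mapsto(-\Si,-\mu,-\nu)$. We shall prove that they are equal for every ball. Two lemmas are needed.

\begin{lem}\label{refl}
Let $\Si=\{\ga:|\ga|^2\le r\}$, $|\mu|^2=|\nu|^2=r$ and $\nu-\mu\in Q$. Let $b$ denote either $a$ or $\chi$.
\begin{enumerate}
\item If $\mu_i\notin\bZ$ and $\mu_i<0<\nu_i$, then $b_\Si(\nu,\mu)=0$.
\item If $\mu_i\notin\bZ$ and $\mu_i\nu_i>0$, then $b_\Si(\nu,\mu)=b_\Si(s_i\nu,s_i\mu)$.
\item If $\mu_i\in\bZ_{\le0}$, then $a_\Si(\nu,\mu)=a_\Si(s_i\nu,\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (2) we may assume $\mu_i<0$. Translate $\Si$, $\mu$ and $\nu$ by $c=\lceil\mu_i\rceil\rho-\mu$, keeping the notation. Now $\mu,\nu\in X$, $\mu_i\le0$, and $\Si$ has center $c$ with $0\le c_i<1$. By Lemma \ref{ext} for $J=\{i\}$, the function $a_\Si(\cdot,\mu)$ is $s_i$-invariant. This proves (3), where $c_i=0$. From now on $0<c_i<1$.

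We show that $\chi_\Si(\cdot,\mu)$ is also $s_i$-invariant. Put $\tau\ga=s_i\ga+\al_i$. By \eqref{string}, $\tau\mu\notin\Si$, and for $\ga\in\Si\cap X$ we have $s_i\ga\in\Si$ if $\ga_i\le0$ and $\tau\ga\in\Si$ if $\ga_i\ge1$. Let $\Omega\ni\mu$ be the intersection of $\Si$ with finitely many cosets of $\bZ\al_i$ in $X$. Consider two spaces of $\bQ$-valued functions:
\begin{itemize}
\item $\mathcal F_0$ consists of the $s_i$-invariant functions on $X$ supported in $\Omega$;
\item $\mathcal F_1$ consists of the functions on $\Omega$ with $g(\tau\ga)=-g(\ga)$ whenever $\ga,\tau\ga\in\Omega$.
\end{itemize}
In both spaces the values at the points of $\Omega$ with $\ga_i\le0$ are arbitrary and determine the function, so the dimensions agree. Since $d(\tau\be)=-d(\be)$, the unitriangular matrix $(d(\ga'-\ga))_{\ga',\ga\in\Omega}$ maps $\mathcal F_0$ into $\mathcal F_1$, hence onto it. The indicator function of $\mu$ lies in $\mathcal F_1$, so $\chi_\Omega(\cdot,\mu)\in\mathcal F_0$. Taking $\Omega$ large proves the invariance.

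In case (1) we have $\nu_i\ge1$. Then $s_i\nu\notin\Si$ by \eqref{string}, and the invariance gives $b_\Si(\nu,\mu)=0$.

In case (2) we have $\nu_i\le0$, and the claim has become $b_\Si(\nu,\mu)=b_{s_i\Si}(s_i\nu,s_i\mu)$. Put $g=b_\Si(\cdot,\mu)$ and
\[
g'(\ga)=b_{s_i\Si}(s_i\nu,\ga)=b_{-s_i\Si}(-\ga,-s_i\nu).
\]
The above argument applies to the ball $-s_i\Si$ and the point $-s_i\nu$, so $g'$ is $s_i$-invariant as well. It remains to check that $g(s_i\nu)=g'(\mu)$. For $b=a$, both numbers equal $\dim1_{s_i\nu}R_\Si1_\mu$, by Lemma \ref{ext}, its right version and the equality $R_\Si=R_{s_i\Si}$. For $b=\chi$, both functions are supported in $\Si\cap s_i\Si$. Summing first over $\ga$ gives $\langle g',g\rangle=g'(\mu)$, and summing first over $\ga'$ gives $\langle g',g\rangle=g(s_i\nu)$.
\end{proof}

Real balls are the sets $\{f\le0\}$, where $f$ runs over the affine space of functions of the form $|\ga|^2+(\text{affine function of }\ga)$.

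\begin{lem}\label{mono}
Let $\mu<\nu$. Assume that $a(\nu',\mu')=\chi(\nu',\mu')$ for all balls whenever $\hgt(\nu'-\mu')<\hgt(\nu-\mu)$. Put $\partial_\Si=a_\Si(\nu,\mu)-\chi_\Si(\nu,\mu)$. If real balls $\Si,\Si'$ contain $\mu,\nu$ and $\Si'\cap[\mu,\nu]\subset\Si$, then $0\le\partial_\Si\le\partial_{\Si'}$.
\end{lem}

\begin{proof}
Let $\Si=\{f\le0\}$ and $\Si'=\{f'\le0\}$. Subtracting a small constant, we may assume that $f,f'$ have no zeros in $[\mu,\nu]$. The conditions $f(\xi)=0$, $\xi\in[\mu,\nu]$, define distinct hyperplanes in the space of functions. After a small perturbation, the segment from $f$ to $f'$ crosses them one at a time, and each crossing removes a point from the ball. So we may assume that $\Si'\cap[\mu,\nu]$ is obtained from $\Si\cap[\mu,\nu]$ by removing one point $\xi\ne\mu,\nu$. The definitions give
\begin{align*}
a_\Si(\nu,\mu)&\le a_{\Si'}(\nu,\mu)+a_\Si(\nu,\xi)\,a_\Si(\xi,\mu),\\
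\chi_\Si(\nu,\mu)&=\chi_{\Si'}(\nu,\mu)+\chi_\Si(\nu,\xi)\,\chi_\Si(\xi,\mu).
\end{align*}
The two products are equal by assumption, so $\partial_\Si\le\partial_{\Si'}$. A ball containing all of $[\mu,\nu]$ has $\partial=0$ by \eqref{den}. Comparing it with $\Si$ gives $\partial_\Si\ge0$.
\end{proof}

\begin{thm}\label{ball}
For every ball $\Si$ and every commutative ring $k$, the $k$-module $A_\Si(\nu,\mu)$ is free of rank $\chi_\Si(\nu,\mu)$.
\end{thm}

\begin{proof}
A finitely generated abelian group with the same dimension over all fields is free. So we may assume that $k$ is a field, that $\Si=\{f\le0\}$ is real and contains $\mu,\nu$, and that $\be=\nu-\mu>0$. We use induction on $\hgt\be$. By Lemma \ref{mono} we are free to shrink $\Si\cap[\mu,\nu]$, as long as $\Si$ remains a ball containing $\mu,\nu$.

The affine function of $\hgt(\ga-\mu)$ that agrees with $f$ at $\mu$ and $\nu$ is nonpositive on $[\mu,\nu]$. Subtracting it, we may assume $f(\mu)=f(\nu)=0$.

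{\it Case 1: $\be_i>0$ for some $i$.} If $\be$ is a multiple of $\al_i$, then $\Si\supset[\mu,\nu]$ and we are done. Otherwise add to $f$ a small affine function that vanishes at $\mu,\nu$ and is not constant in the direction $\al_i$. This can only shrink $\Si\cap[\mu,\nu]$, and it lets us assume $\mu_i-c_i\notin\bZ$. Translate the center to $0$. Then $\mu_i<\nu_i$ are non-integers. If they have different signs, Lemma \ref{refl}(1) applies. Otherwise Lemma \ref{refl}(2) replaces $\be$ by $s_i\be$, which has smaller height or lies outside $Q_+$.

{\it Case 2: $\be_i\le0$ for all $i$.} Translate $\mu$ to $0$. Then $f=p+\theta$, where $p(\ga)=(\ga,\ga-\be)$ and $\theta$ is linear with $\theta(\be)=0$. Write $\be=\sum n_i\al_i$ and $\ga=\sum t_in_i\al_i\in[0,\be]$, with $i$ in the support of $\be$ and $0\le t_i\le1$. As in Kac's treatment of the fundamental region \cite{Kac2},
\[
p(\ga)=-\sum_it_i(1-t_i)n_i(\al_i,\be)-\sum_{i<j}(t_i-t_j)^2n_in_j(\al_i,\al_j)\ge0 .
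\]
Replacing $f$ by $p+t\theta$ with small $t>0$ shrinks $\Si\cap[0,\be]$ to the set $\{p=0,\ \theta\le0\}$.

If $p(\ga)=0$, then $t_i$ is constant on each connected component of the support. The components of $\be$ are pairwise orthogonal and have nonpositive squares. Therefore $|\ga'-\ga|^2\le0$ for any two points $\ga<\ga'$ of $\Si\cap[0,\be]$. This gives $d(\ga'-\ga)=0$, so $\chi_\Si(\be,0)=0$. It also shows that $\Si\cap[0,\be]$ contains no $m\al_i$ with $m>0$. Since the $e_i^{(m)}$ generate $U$, we get $a_\Si(\be,0)=0$.
\end{proof}

\begin{example}
Let $\fg=\mathfrak{sl}_3$, $\mu=0$ and $\nu=2\al_1+2\al_2$. The ball with center $\al_1+\al_2$ and with $\mu,\nu$ on its boundary omits only $2\al_1$ and $2\al_2$ from $[\mu,\nu]$. Here $a_\Si(\nu,\mu)=3-2$, and $\chi_\Si(\nu,\mu)=4-4+1$.
\end{example}

\section{Peter-Weyl theorem for parabolic groups}\label{s3}

In this section $J$ is of finite type.

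\subsection{Characters}
We call $c$ \emph{generic} if $\phi$ is injective on $X$ and $0<c_j<1$ for $j\in J$. Fix a generic $c$, and write $\mu\prec\nu$ if $\phi(\mu)<\phi(\nu)$. By \eqref{string}, the largest element of a $W_J$-orbit is the one in $X_J^-$. Hence $R_{\preceq\xi}=R_{\prec\xi}$ for $\xi\notin X_J^-$. For $\xi\in X_J^-$ put
\[
\Delta_\xi=R_{\preceq\xi}1_\xi,\qquad\Delta_\xi^o=1_\xi R_{\preceq\xi}.
\]

\begin{lem}\label{orth}
The weight spaces of $\Delta_\xi$ and $\Delta_\xi^o$ are free of finite rank, $1_\xi R_{\preceq\xi}1_\xi=k$, and $\langle\ch\Delta^o_\eta,\ch\Delta_\xi\rangle=\delta_{\xi\eta}$.
\end{lem}

\begin{proof}
Let $\Si=\{\phi\le\phi(\xi)\}$. Lemma \ref{ext} gives $\Delta_\xi=S_\Si1_\xi$. Its right version, for the center $w_Jc$, gives $\Delta_\xi^o\simeq1_{w_J\xi}R_{w_J\Si}=1_{w_J\xi}S_{w_J\Si}$. Theorem \ref{ball} now proves the first two claims and shows that
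\[
\ch\Delta_\xi=\chi_\Si(\cdot,\xi),\qquad\ch\Delta_\xi^o=\chi_{w_J\Si}(w_J\xi,\cdot).
\]
Thus $\langle g,\ch\Delta_\xi\rangle=g(\xi)$ for $g$ supported in $\Si$, and $\langle\ch\Delta_\xi^o,g\rangle=g(w_J\xi)$ for $g$ supported in $w_J\Si$. All these characters are $W_J$-invariant. So the first formula settles the case $\eta\preceq\xi$, and the second, applied to $\eta$, settles the case $\xi\prec\eta$.
\end{proof}

\begin{prop}\label{gen}
For generic $c$ and $\xi\in X_J^-$, multiplication gives an exact sequence
\begin{equation}\label{seq}
0\to\Delta_\xi\T_k\Delta_\xi^o\to R_{\preceq\xi}\to R_{\prec\xi}\to0 .
\end{equation}
The weight spaces of its terms are free of finite rank.
\end{prop}

\begin{proof}
Only exactness on the left is in question. Let first $k=\bQ$. For $\eta\in X_J^-$ let $L_\eta$ be the simple $\mathfrak l$-module with lowest weight $\eta$, and let $N_\eta=\mathrm U(\mathfrak u)\T L_\eta$ be the induced $R$-module. By the Weyl character formula,
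\[
\langle\ch\Delta_\xi^o,\ch N_\eta\rangle=\sum_{w\in W_J}\sgn(w)\dim\Delta_\xi^o1_{w(\eta-\rho)+\rho}=\dim\Delta^o_\xi\T_RN_\eta .
\]
The characters $\ch\Delta_\xi$ are $W_J$-invariant, and $\ch\Delta_\xi$ equals $e^\xi$ plus terms of weights $>\xi$. Hence $\ch N_\eta$ is a linear combination of the $\ch\Delta_\xi$ with $\xi\ge\eta$, finite in each weight. Lemma \ref{orth} determines the coefficients:
\begin{equation}\label{count}
\ch N_\eta=\sum_{\xi\in X_J^-}\dim(\Delta^o_\xi\T_RN_\eta)\,\ch\Delta_\xi .
\end{equation}
On the other hand, each weight space of $N_\eta$ has a finite filtration whose subquotients are the weight spaces of the images of the maps
\[
\Delta_\xi\T(\Delta_\xi^o\T_RN_\eta)\to R_{\preceq\xi}\T_RN_\eta .
\]
By \eqref{count} all these maps are injective. The projective $R_{\preceq\xi}$-module $R_{\preceq\xi}1_\mu$ is integrable. It is therefore a quotient, and so a summand, of a direct sum of modules $R_{\preceq\xi}\T_RN_\eta$. This proves \eqref{seq} over $\bQ$.

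Over $\bZ$ the left term is torsion free by Lemma \ref{orth}, so \eqref{seq} is exact. By (F), each weight space of $R_{\preceq\xi}$ or $R_{\prec\xi}$ is a finite iterated extension of free modules of finite rank. Hence \eqref{seq} splits over $\bZ$ and stays exact over any $k$.
\end{proof}

\begin{cor}\label{BGG}
Let $c$ be generic.
\begin{enumerate}
\item If $k$ is a field of characteristic zero, the projective integrable module $N_\eta$ has a filtration in which $\Delta_\xi$ occurs $[\Delta_\xi^o:L_\eta^o]$ times. Here $L_\eta^o$ is the simple right $\mathfrak l$-module with the same weights as $L_\eta$. The same holds with left and right exchanged.
\item Let $J=\emptyset$ and let $k$ be any field. For each interval $\Omega\subset X$ the algebra $S_\Omega$ is quasi-hereditary with respect to $\prec$, with standard modules $1_\Omega\Delta_\xi$, $\xi\in\Omega$. The space $\Ext^n_S(\Delta_\xi,(\Delta_\eta^o)^\vee)$ is $k$ if $n=0$, $\xi=\eta$, and is zero otherwise.
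\end{enumerate}
\end{cor}

\begin{proof}
For (1), tensor \eqref{seq} with $N_\eta$ or with its right analogue; both functors are exact on integrable modules. For (2), note that $S_\Omega=1_\Omega S1_\Omega$. Multiplying \eqref{seq} by $1_\Omega$ on both sides gives a heredity chain. The bar complex computing the $\Ext$ groups involves only weights in $\Omega=[\xi,\eta]$. So they can be computed over $S_\Omega$, where the claim is the orthogonality of standard and costandard modules \cite{CPS}.
\end{proof}

\subsection{Tensor products over highest weight algebras}
We use the notation $\bW_r$, $\bW_r^o$, $\A_r$ from the Introduction, now for $c\in E\T\bR[\ep]$.

\begin{thm}\label{thmB}
Assume that $0\le c_j\le1$ for $j\in J$. For every commutative ring $k$ and every $r$ the sequence
\[
0\to\bW_r\T_{\A_r}\bW_r^o\to R_{\le r}\to R_{<r}\to0
\]
is exact, and the weight spaces of its terms are free of finite rank. The sub-bimodules $R_{\le r}^\vee$ exhaust $k[P_J]$, and $\gr k[P_J]\simeq\bigoplus_r(\bW_r\T_{\A_r}\bW_r^o)^\vee$.
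\end{thm}

\begin{proof}
Take $n$ greater than the degree of $c$ in $\ep$. Choose $u,u'\in E$ such that $(u',\cdot)$ is injective on $X$, $u_j>0$ if $c_j=0$, and $u_j<0$ if $c_j=1$. Then
\begin{equation}\label{pert}
c'=c+\ep^nu+\ep^{n+1}u'
\end{equation}
is generic, and for its order $\phi(\mu)<\phi(\nu)$ implies $\mu\prec\nu$. By Proposition \ref{gen} and (F), the weight spaces of $R_{\le r}$ and $R_{<r}$ are free of finite rank. Moreover, the kernel of $R_{\le r}\to R_{<r}$ has a filtration, finite in each weight, with subquotients $\Delta_\xi\T\Delta_\xi^o$ for $\xi\in X_J^-$, $\phi(\xi)=r$.

For such $\xi$, consider in $\bW_r\T_{\A_r}\bW_r^o$ the sum of the images of $R_{\le r}1_{\xi'}\T1_{\xi'}R_{\le r}$ over $\xi'\succeq\xi$. These sums form a filtration compatible with the previous one. The kernel of $R_{\le r}\to R_{\preceq\xi}$ is generated by the $1_{\xi'}$ with $\xi'\in X_J^-$, $\xi'\succ\xi$, $\phi(\xi')=r$. For these $\xi'$ we have
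\[
x1_{\xi'}y1_\xi\T1_\xi z=x1_{\xi'}\T1_{\xi'}y1_\xi z,
\]
and similarly on the other side. So the subquotient at $\xi$ is a quotient of $\Delta_\xi\T\Delta_\xi^o$. By Proposition \ref{gen} multiplication is bijective on the subquotients, which proves exactness.

Over $\bZ$, every finite set of weights lies in a ball $\{\phi\le r\}$. Conversely, by (F), an element of $R_{\le r}^\vee$ is a functional on some $R_\Omega$ with $\Omega$ finite. Hence $\bZ[P_J]=\bigcup_rR_{\le r}^\vee$ by \eqref{fun}. The inclusions between the $R_{\le r}^\vee$ split over $\bZ$, so the statement survives base change.
\end{proof}

\begin{rem}\label{sharp}
Let $\fg=\mathfrak{sl}_3$, $J=\{1\}$, $k=\bQ$. Take an irrational $c_1>1$ and $c_1+2c_2=3$. Put $\nu=\al_1+2\al_2$ and $r=\phi(\al_2)$. Then $\al_2$ is the only weight with $\phi=r$. The weights of the modules $\bQ\oplus\mathfrak u$ and $\mathfrak u\oplus\Lambda^2\mathfrak u$ lie in the ball, so $1_\nu\bW_r\T_{\A_r}\bW_r^o1_0\ne0$. The weights $-\al_1$ and $2\al_2$ lie outside it, so $R_{\le r}1_0$ is a quotient of $\bQ\oplus\mathfrak u$ and $1_\nu R_{\le r}1_0=0$. Thus Theorem \ref{thmB} fails for this $c$.
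\end{rem}

\section{Peter-Weyl theorem for parahoric groups}\label{s4}

\subsection{Weyl modules}
Let $\fg$ be affine, with $I=\{0\}\sqcup I_0$ numbered as in \cite{Kac1}, and let $J\subsetneq I$. We take $X=\bigoplus\bZ\Lambda_i\oplus\bZ\delta$. The weights of level zero form a lattice $\bar X\oplus\bZ\delta$, and the form is positive definite on $\bar X$. A bar denotes the projection along $\delta$. The parahoric group $\cP_J$ is the quotient of the kernel of the character $\delta$ of $P_J$ by the central one-dimensional torus.

The shift $1_\mu\mapsto1_{\mu+\delta}$ is an automorphism of $R$. Identifying $1_\mu$ with $1_{\mu+\delta}$ in the level zero part of $R$ gives a graded algebra $\bar R$ with idempotents $1_\mu$, $\mu\in\bar X$. Dually, $k[\cP_J]$ is the quotient of the level zero part of $k[P_J]$ by the relation $e^\delta=1$.

Choose $c\in\bar X\T\bR[\ep]$ such that $\phi$ is injective on $\bar X$ and $0<c_j<1$ for $j\in J$. This is possible because the $h_j$, $j\in J$, are linearly independent on $\bar X$. Order $\bar X$ by $\phi$, and for $\la\in\bar X\cap X_J^-$ define
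\[
\bW_\la=\bar R_{\preceq\la}1_\la,\qquad\bW_\la^o=1_\la\bar R_{\preceq\la},\qquad\A_\la=1_\la\bar R_{\preceq\la}1_\la .
\]
Put $\zeta=\la-c$. By Lemma \ref{ext},
\begin{equation}\label{pres}
\bW_\la=U\Big/\sum_{|\zeta+\bar\ga|>|\zeta|}UU_\ga .
\end{equation}
In particular $\A_\la$ is nonnegatively graded, with degree zero part $k$. The module \eqref{pres} depends only on the finite set of $\bar\ga\in\bar Q$ with $|\zeta+\bar\ga|\le|\zeta|$. So in studying it we may replace $\zeta$ by a nearby real vector in general position.

\begin{lem}\label{free}
The modules $\bW_\la$ and $\bW_\la^o$ are free over $\A_\la$, with bases of homogeneous weight vectors.
\end{lem}

\begin{proof}
Let $W_\la=\bW_\la/\bW_\la\A_\la^{>0}$ be the local Weyl module. Take $u=-\rho$ in \eqref{pert}, so that $\la+n\delta$ increases with $n$. Up to grading shifts, $\Delta_{\la+n\delta}=W_\la$ and $\Delta_{\la+n\delta}^o=\bW_\la^o$. Multiplying \eqref{seq} by $1_\la$ on the right gives
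\[
\bW_\la\A_\la^{\ge n}\big/\bW_\la\A_\la^{>n}\simeq W_\la\T\A_\la^n .
\]
Hence a homogeneous $k$-basis of $W_\la$ lifts to an $\A_\la$-basis of $\bW_\la$. For $\bW_\la^o$ take $u=\rho$.
\end{proof}

\begin{lem}\label{fin}
The algebra $\A_\la$ is commutative, and $\bW_\la$, $\bW_\la^o$ have finite rank over it.
\end{lem}

\begin{proof}
By freeness we may take $k=\bQ$. The generator $v$ of \eqref{pres} is killed by the positive root spaces with $(\zeta,\be)>0$. Let $\fn'\subset\fn_+$ be spanned by the root spaces with $(\zeta,\be)<0$, and let $\fn^{im}\subset\fn_+$ be the abelian algebra spanned by the imaginary ones. By the PBW theorem $\bW_\la=\mathrm U(\fn')\mathrm U(\fn^{im})v$. So $\A_\la$ is a quotient of $\mathrm U(\fn^{im})$.

In $W_\la$ we also have $\fn^{im}v=0$. In the loop realization, $\fn'$ is spanned by the vectors $xt^{6m}$, $m\ge0$, where $x$ runs over finitely many root vectors with roots $0<\be<6\delta$. Let $y$ be the root vector completing $x$ to an $\mathfrak{sl}_2$-triple. Garland's identity (\cite{Gar}, see also \cite[Lemma 1.3]{CP}) gives
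\[
(yt^6)^{(m)}x^{(m+1)}v=\pm\,xt^{6m}v\quad\text{in }W_\la .
\]
The left side vanishes for large $m$, since $W_\la$ has finitely many weights modulo $\delta$. Thus all but finitely many root vectors of $\fn'$ kill $v$. The PBW monomials of bounded length in the remaining ones span $W_\la$, so $\dim W_\la<\infty$.

Finally, $\sigma$ identifies $\bW_\la^o$ with the left module attached to $-w_J\la$ and $-w_Jc$.
\end{proof}

\subsection{Highest weight algebras}
For $i\in I_0$ let $d_i$ be the least positive number such that $d_i\delta-\al_i$ is proportional to a root. By \cite[Proposition 6.3]{Kac1}, $d_i=1$ unless $\al_i$ is long and $\fg$ is twisted of type other than $A_{2l}^{(2)}$, in which case $d_i$ is the order of the twist. Let $\zeta^-$ be the $I_0$-antidominant Weyl conjugate of $\zeta$, and put $m_i=\lfloor-\zeta^-_i\rfloor$.

\begin{prop}\label{poly}
The algebra $\A_\la$ is a polynomial ring over $k$ in variables $z_{i,m}$ of degree $md_i$, where $i\in I_0$ and $1\le m\le m_i$.
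\end{prop}

\begin{proof}
We may take $k=\bZ$. For $\mu,\nu\in\bar X\T\bR$ with $|\mu|=|\nu|$, let $M(\nu,\mu)$ be the direct sum of the $A_\Si(\mu+\be,\mu)$ over $\be\in Q$ with $\bar\be=\nu-\mu$, where $\Si=\{|\ga|^2\le|\mu|^2\}$. It is graded by $\be$, and Lemma \ref{refl} applies to its graded rank. Put $\A(\mu)=M(\mu,\mu)$, so that $\A_\la=\A(\zeta)$.

If $\zeta_i\notin\bZ$, the algebras $\A(\zeta)$ and $\A(s_i\zeta)$ are isomorphic. Indeed, after the translation in the proof of Lemma \ref{refl}, Lemma \ref{ext} and its right version identify them with the corners of $R^{\{i\}}_\Si$ (taken modulo the shift by $\delta$) at two equivalent idempotents. So we may assume that $\zeta=\zeta^-$ is real and in general position.

As $t$ grows from $0$ to $1$, the set $\{\ga\in\bar Q:|t\zeta+\ga|\le|t\zeta|\}$ grows, one point at a time. For small $t$ it is $\{0\}$, and $\A(t\zeta)=\bZ$. Suppose that $\ga$ enters at $\eta=t\zeta$, and put $\eta'=\eta+\ga$. Then $\eta,\eta'$ are the only points of $\eta+\bar Q$ of length $|\eta|$. In particular,
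\begin{equation}\label{int}
\text{if $\be$ is a real root and $\langle\be^\vee,\eta\rangle\in\bZ$, then $\eta'\equiv s_\be\eta$ modulo $\delta$.}
\end{equation}
Write $A=\A(\eta)$, $A'=\A(\eta')$, $M=M(\eta',\eta)$ and $M'=M(\eta,\eta')$. Just before this moment the algebra is $A/M'M$, and just after it the algebra is $A$.

Perturb the center so that either $\eta$ or $\eta'$ becomes the farther point, and apply Lemma \ref{free} and Theorem \ref{thmB} with $J=\emptyset$. We find that $M$ is a free right $A$-module, $M'$ is a free right $A'$-module, and $M'M\simeq M'\T_{A'}M$.

{\it Case 1: $\eta_i\notin\bZ$ for all $i\in I_0$.} We claim that $M=0$, so the algebra does not change. If $\eta'_i>0$ for some $i\in I_0$, this is Lemma \ref{refl}(1). Otherwise $\eta,\eta'$ lie in the same open chamber. By \eqref{int}, every real coroot takes non-integer values of the same sign on them. So by Lemma \ref{refl}(2), $M_\be\ne0$ would imply $W\be\subset Q_+$. An element of least height in $W\be$ would then be antidominant, contradicting $|\be|^2=|\ga|^2>0$.

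{\it Case 2: $\eta_i=-m\in\bZ$ for some $i\in I_0$.} Then $\eta'\equiv s_i\eta$. By Lemma \ref{refl}(3), $M$ has the graded rank of $A$ shifted by $m\al_i$. So $M$ is free over $A$ on one generator $x$ of degree $m\al_i$.

We show that $M'$ also has rank one. Let $\be$ be the positive root proportional to $d_i\delta-\al_i$, and let $\Pi=\bR\be+\bR\delta$. Two properties hold:
\begin{itemize}
\item $\be$ spans an extreme ray of the cone generated by the positive roots in $\Pi$;
\item the coroots of real roots outside $\Pi$ take non-integer values of the same sign on $\eta$ and $\eta'$.
\end{itemize}
The second follows from \eqref{int}, since the two chambers are adjacent. If $\be$ is not simple, choose $j$ with $\be_j>0$. A simple root in $\Pi$ spans an extreme ray, and the two extreme rays have negative scalar product. Hence $\al_j\notin\Pi$. So $s_j$ lowers the height of $\be$, preserves both properties and, by Lemma \ref{refl}(2), preserves the graded ranks of $M'$ and $A'$. Iterating, we make $\be$ simple.

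The number $m'=-\langle\be^\vee,\eta'\rangle$ equals $m$ or $2m$, so Lemma \ref{refl}(3) applies. Thus $M'$ is free over $A'$ on one generator $x'$, whose degree in the original notation is $m'\be=m(d_i\delta-\al_i)$.

It follows that $M'M\simeq M'\T_{A'}M$ is freely generated over $A$ by $z=x'x$. So $z$ is a non-zero-divisor of degree $md_i\delta$ in the commutative connected graded ring $A$. By induction $A/zA$ is a polynomial ring, hence $A$ is a polynomial ring with the additional variable $z$. Case 2 occurs exactly once for each pair $(i,m)$ with $1\le m\le m_i$.
\end{proof}

\subsection{The theorem}
The level sets of $\phi$ on $\bar X\oplus\bZ\delta$ are the cosets $\la+\bZ\delta$. We restrict Theorem \ref{thmB} to level zero and pass to the quotient by the shift. Together with Lemmas \ref{free}, \ref{fin} and Proposition \ref{poly}, this gives the following.

\begin{thm}\label{thmA}
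Over any commutative ring $k$, the sub-bimodules $\bar R_{\preceq\la}^\vee$ exhaust $k[\cP_J]$, and
\[
\gr k[\cP_J]\simeq\bigoplus_{\la\in\bar X\cap X_J^-}\big(\bW_\la\T_{\A_\la}\bW_\la^o\big)^\vee .
\]
The algebra $\A_\la$ is the polynomial ring of Proposition \ref{poly}, and $\bW_\la$, $\bW_\la^o$ are free $\A_\la$-modules of finite rank.
\end{thm}

\begin{example}
Let $\fg$ be the untwisted affinization of the Lie algebra of $G$, and let $J=I_0$. Garland's basis \cite[Theorem 5.8]{Gar} presents $U_\bZ\cap\mathrm U(\mathfrak u)$ as a product of three lattices. They are the graded duals of the coordinate rings of the three factors in the Gauss decomposition of $\ker(G[[t]]\to G)$. Hence $\cP_J=G[[t]]$ over $\bZ$.

The global Weyl module of highest weight $w_J\la$ is the universal integrable module generated by a vector of weight $\la$ that is killed by the divided powers of all currents with negative finite root. Its weights lie in the convex hull of $W_J\la$, so they are $\preceq\la$. Conversely, $\la-m\al\succ\la$ for every positive finite root $\al$ and $m>0$, because $\la-c$ is antidominant. So this module is our $\bW_\la$. The same argument applies to $\bW^o_\la$, and $m_i=-\la_i$. Thus Theorem \ref{thmA} gives the theorem of \cite{FKhM1} over any ring.

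For $J\subset I_0$ and $c=\ep u$ with $u$ generic and dominant, our order refines the Cherednik order used in \cite{FKhMO,FKhM2}.
\end{example}

\section{Demazure modules}\label{s5}

\subsection{Thin and thick modules}
We return to arbitrary symmetrizable $\fg$, and $k$ is a field. Let $\Lambda\in X$ be dominant, and let $V(\Lambda)$ be the irreducible highest weight module over $\bQ$, with extremal vectors $v_\xi$, $\xi\in W\Lambda$. Its weights satisfy $|\ga|^2\le|\Lambda|^2$, with equality only on $W\Lambda$ \cite[Proposition 11.4]{Kac1}. The thin Demazure module is $D_\xi=k\T U_\bZ v_\xi$. We use the theorem of Kumar and Mathieu (\cite{Mat1}, \cite[Chapter VIII]{Kum}) in the following form: over $\bQ$, if $\xi_i>0$, then $D_{s_i\xi}$ is the largest integrable quotient of $R^{\{i\}}\T_SD_\xi$.

Let $V^o=k\T v^o_\Lambda U_\bZ$ be the right Weyl module of highest weight $\Lambda$, with extremal vectors $v_\xi^o$. The thick Demazure module is $D^\xi=v^o_\xi R$. We put $K^\xi=D^\xi/\sum_{D^\eta\subsetneq D^\xi}D^\eta$.

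For real $c$ and $\xi\in X$ let $M_\xi^c=S_\Si1_\xi$, where $\Si=\{\phi\le\phi(\xi)\}$. This is the module $\Delta_\xi$ for $J=\emptyset$ and the generic center $c+\ep\rho+\ep^2u'$. Indeed, for this center $\ga>\xi$ and $\phi(\ga)=\phi(\xi)$ imply $\ga\prec\xi$.

\begin{prop}\label{dem}
For $\xi\in W\Lambda$ one has $M_\xi^0\simeq D_\xi$. If $J$ is of finite type, $\xi\in W\Lambda\cap X_J^-$ and the center is $\ep\rho+\ep^2u'$, then $\Delta_\xi\simeq D_\xi$ and $\Delta_\xi^o\simeq K^\xi$.
\end{prop}

\begin{proof}
There is a surjection $M_\xi^0\to D_\xi$. By Theorem \ref{ball} it is enough to show that it is bijective over $\bQ$. This is clear for $\xi=\Lambda$. Suppose it holds for $\xi$, and $\xi_i>0$. By Lemma \ref{ext}, $M^0_{s_i\xi}$ is an integrable $R^{\{i\}}$-module. It is generated by a vector of weight $\xi$, and over $U$ this vector generates a quotient of $M_\xi^0=D_\xi$. So $M^0_{s_i\xi}$ is a quotient of $D_{s_i\xi}$, which completes the induction. Lemma \ref{ext} now gives $\Delta_\xi\simeq D_\xi$.

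Let $\Si=\{|\ga|^2\le|\Lambda|^2\}$. The module $1_\Lambda R_\Si=1_\Lambda S_\Si$ surjects onto $V^o$, and its generator is killed by the $e_i^{(m)}$ with $m>\Lambda_i$. So it equals $V^o$ over $\bQ$ \cite[Corollary 10.4]{Kac1}, and then over $k$ by Theorem \ref{ball}. Multiply \eqref{seq} by $1_\Lambda$ on the left. Since $1_\Lambda\Delta_\xi=k$, this identifies $\Delta_\xi^o$ with the image of $D^\xi$ in $V^o/\sum_{\eta\succ\xi}D^\eta$.

The module $D^\eta$ depends only on $W_J\eta$. If $\eta\in X_J^-$ and $D^\eta\subset D^\xi$, then $1_\xi S_\Si1_\eta=1_\xi R_\Si1_\eta\ne0$. So $\eta\le\xi$, and hence $\eta\succeq\xi$. Therefore $K^\xi$ surjects onto $\Delta_\xi^o$. The same argument shows that $D^\eta=D^\xi$ only for $\eta\in W_J\xi$. Thus every weight of $K^\xi$ lies in $W_J\xi$ or has smaller square than $\xi$, and $K^\xi$ is a quotient of $\Delta_\xi^o$. The weight spaces are finite-dimensional, so $\Delta_\xi^o\simeq K^\xi$.
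\end{proof}

Together with Proposition \ref{gen} and Corollary \ref{BGG}, this proves Theorem C(1). In affine type the Tits cone contains all weights of positive level. So Corollary \ref{BGG}(1) gives the higher level BGG reciprocity for every affine type and every parahoric subalgebra.

\subsection{Demazure flags}

\begin{thm}\label{flags}
Let $c,\omega\in E$ with all $\omega_i\ge0$, and let $\Omega=[\xi,\nu]\subset X$. Then $1_\Omega M_\xi^c$ has a filtration by modules $1_\Omega M_\eta^{c-\omega}$, $\eta\in\Omega$. In particular, for dominant $\omega\in X$ the module $D_\xi\T k_\omega$ has a filtration by Demazure modules.
\end{thm}

\begin{proof}
Put $\phi_t(\ga)=|\ga-c+t\omega|^2$ and $M_\eta(t)=1_\Omega M_\eta^{c-t\omega}$. Choose $0=t_0<\dots<t_n=1$ so that the sign of $\phi_t(\ga)-\phi_t(\eta)$ is constant on each interval $(t_p,t_{p+1})$, for all $\ga,\eta\in\Omega$. Fix $t\in(t_p,t_{p+1})$. For $\ga\ge\eta$ this difference is a nondecreasing function of $t$, so $M_\eta(t)=M_\eta(t_{p+1})$.

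On $\Omega$, the inequality $\phi_{t_p}(\ga)<\phi_{t_p}(\ga')$ implies $\phi_t(\ga)<\phi_t(\ga')$. Hence $\{\ga\in\Omega:\phi_{t_p}(\ga)\le\phi_{t_p}(\eta)\}$ is a lower set for the order with center $c-t\omega+\ep\rho+\ep^2u'$. The module $M_\eta(t_p)$ is projective over the corresponding quotient of $S_\Omega$. By Corollary \ref{BGG}(2) it has a filtration by the standard modules $M_{\eta'}(t)=M_{\eta'}(t_{p+1})$. Induction on $p$ proves the first claim.

Now let $c=0$ and let $\omega\in X$ be dominant. Only weights $\eta$ of $D_\xi$ can occur in the filtration. The Tits cone is convex and contains the weights of $V(\Lambda)$, so it contains $\eta+\omega$. Therefore
\[
M_\eta^{-\omega}\T k_\omega=M^0_{\eta+\omega}=D_{\eta+\omega}.
\]
These finitely many modules and $D_\xi$ are finite-dimensional, so for large $\Omega$ the truncation $1_\Omega$ has no effect.
\end{proof}

\end{document}
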